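\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OQ}{\overline{\mathbb{Q}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\ord}{ord}

\title[Height bounds of optimal order]{Height bounds of optimal order for
superelliptic equations and general curves over number fields}
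\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\in K[X,Y]$ define a curve of genus at least $2$ over a number field $K$,
and let $m$ be its degree in $Y$. We show that the solutions $x,y\in K$ of
$F(x,y)=0$ satisfy $h(x)\leq 40m\,h(F)+C$, where $C$ depends only on $K$ and the
degree of $F$. The factor $40m$ cannot be lowered below $m$. For the equation
$f(x)=by^m$ it can be replaced by an absolute constant, and for the integer
solutions of $y^2=x^3+ax+b$ we obtain $|x|\ll_\ve |4a^3+27b^2|^{2+\ve}$, with the
best possible exponent. These results come from a single height inequality for
points on hyperbolic curves, which is uniform in the curve and has the
coefficient $2+\ve$ in every genus. We deduce it from Vojta's conjecture, proved
in effective form in a recent preprint of OpenAI, by means of a new
Milnor--Wood inequality for families of curves over a base of any dimension.
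\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[X,Y]$ be absolutely irreducible, and let $g$ be the genus of the curve
\begin{equation}\label{plane}
F(x,y)=0.
\end{equation}
By theorems of Siegel \cite{Siegel} and Faltings \cite{Faltings}, there are finitely
many integral solutions if $g\geq 1$ and finitely many rational solutions if
$g\geq 2$. Neither proof tells how large these can be. For the equation
\begin{equation}\label{super}
f(x)=by^m,
\end{equation}
where $f$ is a polynomial with simple zeros, Baker \cite{Baker} bounded the
integral solutions, and Schinzel and Tijdeman \cite{ST} bounded the exponent $m$.
B\'erczes, Evertse and Gy\H{o}ry \cite{BEG} made both theorems completely explicit
over the $S$-integers of a number field; see \cite{BBGMOS} for refinements. These
bounds rest on linear forms in logarithms, and are at best exponential in the
logarithmic height of the equation.

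Linear bounds were announced in December 2026. Alp\"oge and an anonymous
collaborator state that if $g\geq2$, $F$ has total degree $n$, and its
coefficients have logarithmic height at most $\eta$, then the rational solutions of
\eqref{plane} satisfy
\begin{equation}\label{alpoge}
h(x),h(y)\leq (15n)^{2\cdot 10^9}(1+\eta)+(15n)^{4\cdot 10^{16}};
\end{equation}
see \cite[Section 2.1]{Asiryan}. OpenAI \cite[Theorem A]{OAI} released a proof of an
effective form of Vojta's conjecture \cite{Vojta} in all dimensions. It yields
linear height bounds for the integral points of any variety all of whose
subvarieties are of log general type, with a coefficient that depends on the
variety \cite[Theorem B]{OAI}.

So the size of the solutions is at most a power of the size of the equation, and
it remains to find out which power. Vojta's inequality answers this only outside
an exceptional subvariety of the space of equations and solutions. One can apply
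it again to the components of that subvariety, and so on, but the outcome then
depends on the geometry of subvarieties about which nothing is known. The
exceptions do change the answer. For the integer solutions of
\begin{equation}\label{cubic}
y^2=x^3+ax+b,
\end{equation}
Vojta's conjecture predicts $|x|\ll\max(|a|^3,|b|^2)^{5/3+\ve}$ apart from finitely
many families, whereas Elkies found a family that needs the exponent $2$; see
\cite{Lang}, \cite{Elkies}.

In this paper we determine the power up to an absolute factor, with no
exceptional equations. Theorem \ref{T_main} bounds the height of a rational or
integral point on any hyperbolic curve by $2+\ve$ times the normalized logarithm of
the discriminant of the field and of the primes of bad reduction. Theorem
\ref{T_plane} replaces the coefficient $(15n)^{2\cdot10^9}$ in \eqref{alpoge} by one
that is linear in the degree, which is the true order of growth. Theorem
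\ref{T_super} does the same job for \eqref{super}, with $m$ fixed or variable, and
Theorem \ref{T_cubic} shows that for \eqref{cubic} the exponent of Elkies is exactly
the right one.

The new ingredient is Theorem \ref{T_geom}, a lower bound for the log canonical class
that holds for all subvarieties of the moduli spaces of curves at once. Over a
one-dimensional base it is in essence the inequality of Milnor \cite{Milnor} and Wood
\cite{Wood}, applied to surface bundles as by Morita \cite{Morita}, and we claim no
novelty there; for related bounds over function fields see \cite{Tan}, \cite{UU},
\cite{Yamanoi}. The general case does not follow by restriction to curves, since
their genus is far larger than their canonical degree. We use instead the
connection that Thurston \cite{Thurston} attached to a family of measures on the
circle (see also \cite{AMN}, and the smoothing technique of Gromov \cite{Gromov}).
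We build the measures from a square integrable holomorphic volume form on the
universal cover of the base. Such forms were used by Boucksom and Diverio
\cite{BD} to prove that certain varieties are of general type.

Theorems \ref{T_main}--\ref{T_cubic} rely on \cite[Theorem A]{OAI}, stated below as
Proposition \ref{P_Vojta}. This is a recent preprint, for which a formal
verification has been reported \cite[Appendix A]{Manin}. A reader who prefers may
regard those four theorems as consequences of Vojta's conjecture. Theorem
\ref{T_geom} is independent of it. Unlike those of \cite{BEG} and \eqref{alpoge}, our
additive constants are not explicit.

\section{Results}

Let $K$ be a number field of degree $d$ and discriminant $D_K$. For a finite set $S$
of prime ideals of its ring of integers $O_K$, let $Q_S$ be the product of their
norms, and put
\[
\delta_K:=\frac1d\log|D_K|,\qquad \sigma(K,S):=\frac1d\log\big(|D_K|\,Q_S\big).
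\]
We write $h$ for the absolute logarithmic height. For a polynomial $F$, we let $h(F)$
be the height of the projective point formed by its coefficients.

Let $g,r\geq0$ be integers with $2g-2+r>0$. A \emph{pointed curve of type $(g,r)$}
over $K$ is a triple $(\cC,E,P)$, where $\cC$ is a smooth, projective, geometrically
connected curve of genus $g$ over $K$, $E$ is a reduced effective divisor of degree
$r$ on $\cC$, and $P\in\cC(K)\setminus E$. It has \emph{good reduction} at a prime
ideal $\fp$ if $\cC$ has a smooth projective model over the local ring at $\fp$ in
which the closure of $E+P$ is \'etale. For $r=0$ this is a condition on $\cC$ alone.
For $r>0$ it includes the condition that $P$ be integral at $\fp$.

After numbering the points of $E$, the triple gives an algebraic point of the
moduli space $\overline{M}_{g,r+1}$ of stable pointed curves. Let $\psi$ be the class
on this space of the cotangent line at the last marked point $P$, and fix a Weil
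height $h_\psi$ for it. If $\cC$ and $E$ are fixed, then $h_\psi(\cC,E,P)$ is a height
of $P$ with respect to $K_\cC+E$. In our main result they are allowed to vary.

\begin{theorem}\label{T_main}
Let $\ve>0$. If $(\cC,E,P)$ is a pointed curve of type $(g,r)$ over $K$ with good
reduction outside $S$, then
\begin{equation}\label{main}
h_\psi(\cC,E,P)\leq(2+\ve)\,\sigma(K,S)+C_1,
\end{equation}
where $C_1$ depends only on $g,r,d,\ve$. If the moduli point of $(\cC,E)$ lies in a
given closed subset of $M_{g,r}$ of dimension at most $1$, then $2+\ve$ may be replaced
by $1+\ve$, with $C_1$ depending also on that subset.
\end{theorem}

For $(g,r)=(0,3)$ the second assertion is the $abc$ inequality, so its coefficient
is best possible. The points with $x\in\Z$ on $y^2=x^{2g+2}+1$ show that for $r=0$ the
coefficient in \eqref{main} must be at least $(g-1)/(g+1)$. We expect that $1+\ve$ is
always admissible, but we have not been able to prove this.

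We now turn to explicit equations. No integrality is needed in the next two
results.

\begin{theorem}\label{T_plane}
Let $F\in K[X,Y]$ be absolutely irreducible, of degree $n$ in $X$ and $m$ in $Y$, and
suppose that the curve $F=0$ has geometric genus $g\geq2$. Then every solution
$x,y\in K$ of \eqref{plane} satisfies
\[
h(x)\leq 40m\,h(F)+\frac{2m}{g-1}\,\delta_K+C_2,
\]
where $C_2$ depends only on $m,n,d$. Whenever $(m-1)(n-1)\geq 2$, the factor $40m$
cannot be replaced by a number smaller than $m$.
\end{theorem}

Let $f=a_0X^n+\dots+a_n\in K[X]$ have degree $n\geq2$ and discriminant $D(f)\neq0$, let
$b\in K^*$, and put $\hh:=h(b:a_0:\dots:a_n)$. For $m\geq2$, the curve \eqref{super} has
genus at least $2$ precisely when $mn\geq10$.

\begin{theorem}\label{T_super}
Let $m\geq2$ and $mn\geq10$. Every solution $x,y\in K$ of \eqref{super} satisfies
\begin{align}
h(x)&\leq 680\,\hh+34\,\delta_K+C_3,\label{super-x}\\
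m\,h(y)&\leq 23n\,\hh+9\,\delta_K+C_3\qquad\text{if } m\geq18,\label{super-m}
\end{align}
where $C_3$ depends only on $n$ and $d$.
\end{theorem}

Unless $y$ is zero or a root of unity, $h(y)$ has a positive lower bound in terms of
$d$, so \eqref{super-m} is a version of the Schinzel--Tijdeman theorem. Both
coefficients of $\hh$ have the right order of magnitude. Indeed, for
$f=X^n-X+2^j$, $b=1$, $x=2^j$, $y=2$, $m=jn$ one has $h(x)=\hh$ and $m\,h(y)=n\hh$.

\begin{theorem}\label{T_cubic}
Let $\ve>0$, and let $a,b\in\Z$ with $4a^3+27b^2\neq0$. Every solution $x,y\in\Z$ of
\eqref{cubic} satisfies
\[
|x|\leq C_4\,|4a^3+27b^2|^{2+\ve},
\]
where $C_4$ depends only on $\ve$. The exponent $2$ is best possible, even if
$|4a^3+27b^2|$ is replaced by $\max(|a|^3,|b|^2)$.
\end{theorem}

The constants $C_1,\dots,C_4$ are effectively computable, as the data in Proposition
\ref{P_Vojta} are. Our proofs pass through finitely many varieties, each computable
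from an exceptional set in the one before, and when a divisor is known to be big,
a decomposition into an ample and an effective part can be found by a search.

Our last result is geometric.

\begin{theorem}\label{T_geom}
Let $V$ be a smooth complex projective variety of positive dimension, and $B$ a
reduced normal crossings divisor on $V$. Suppose that $V$ carries a family of stable
$(r+1)$-pointed curves of genus $g$ which is smooth over $V\setminus B$, and whose
moduli map is generically finite onto its image. Then
\[
2(K_V+B)-\psi
\]
is pseudo-effective. If $\dim V=1$, then $\deg\psi\leq\deg(K_V+B)$.
\end{theorem}

\section{Notation and auxiliary results}

Number fields are taken inside $\OQ\subset\mathbb{C}$. We use the same letter for a
divisor class and for its pull-backs. The symbol $O(1)$ denotes a quantity bounded
in terms of the parameters allowed in the theorem under discussion and of the
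auxiliary varieties that have been fixed.

\subsection{Discriminant estimates}

\begin{lemma}\label{L_disc}
Let $L/K$ be a finite extension, and $T$ the set of prime ideals of $L$ above $S$.
Then $\sigma(K,S)\leq\sigma(L,T)$. If $L/K$ is unramified outside $S$, then also
$\sigma(L,T)\leq\sigma(K,S)+\log([L:K]!)$.
\end{lemma}

\begin{proof}
Let $e_\fP$ be the ramification index of a prime ideal $\fP$ of $L$, and $d_\fP$ its
exponent in the different of $L/K$. Then
\[
[L:\Q]\big(\sigma(L,T)-\sigma(K,S)\big)
=\sum_{\fP}d_\fP\log N\fP-\sum_{\fP\in T}(e_\fP-1)\log N\fP ,
\]
and $e_\fP-1\leq d_\fP\leq e_\fP-1+\ord_\fP(e_\fP)$ by Dedekind's theorem.
\end{proof}

Adding to $S$ the prime ideals that divide a positive integer $N$ increases
$\sigma(K,S)$ by at most $\log N$. For a compositum we have
$\delta_{Kk}\leq\delta_K+\delta_k$; see \cite[Lemma 3.3]{BEG}.

\subsection{Heights and divisors}

Let $V$ be a projective variety over a number field $k$, with a fixed projective
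model over $O_k$ and an ample divisor $A$. For an effective Cartier divisor $B$, a
finite extension $L/k$ and $z\in V(L)\setminus B$, let $S_B(z)$ be the set of prime
ideals of $L$ modulo which $z$ lies in the closure of $B$. We use the following
standard facts; see \cite[Chapter 2]{BG}.
\begin{itemize}
\item[(H1)] If $G$ is a big divisor, then for some $\eta>0$ we have
$h_G\geq\eta h_A-O(1)$ outside a proper closed subset. Hence if $G$ is
pseudo-effective and $\ve>0$, then $h_G\geq-\ve h_A-O(1)$ outside a proper closed
subset.
\item[(H2)] If $s_0,\dots,s_j$ are global sections of a line bundle $G$, then
$h(s_0(z):\dots:s_j(z))\leq h_G(z)+O(1)$ wherever they do not all vanish.
\item[(H3)] $[L:\Q]^{-1}\log Q_{S_B(z)}\leq h_B(z)+O(1)$.
\end{itemize}

\begin{lemma}\label{L_BDPP}
Let $V$ be a smooth complex projective variety, and $\Omega\subset V$ a non-empty
open set in the complex topology. An $\R$-divisor which has non-negative degree on
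every irreducible curve meeting $\Omega$ is pseudo-effective.
\end{lemma}

\begin{proof}
Every covering family of irreducible curves has a member that meets $\Omega$. Now
apply \cite[Theorems 0.2 and 2.2]{BDPP}.
\end{proof}

\subsection{Moduli of curves}\label{S_moduli}

By Knudsen \cite{Knudsen}, the stack $\Mbar_{g,r+1}$ is the universal curve over
$\Mbar_{g,r}$, and under this identification
\begin{equation}\label{psi}
\psi=\omega(E),
\end{equation}
where $\omega$ is the relative dualizing sheaf and $E$ is the sum of the $r$ marked
sections.

The smooth $r$-pointed curves of genus $g$ with a basis of the $3$-torsion of their
Jacobian are parametrized by a scheme $M'$ over $\Z[1/3]$. It is the preimage of the
locus of smooth curves in a projective $\Z[1/3]$-scheme $\overline{M'}$ which is
finite over $\Mbar_{g,r}[1/3]$; see \cite{Deligne}, \cite[2.24]{deJong}. Let
$\overline{M}\to\overline{M'}$ be the pull-back of the universal curve, and let
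$M\subset\overline{M}$ be the complement of $E$ in the part lying over $M'$. Thus
$\overline{M}$ is projective and carries a family of stable $(r+1)$-pointed curves.
This family has finite moduli map and is smooth over $M$.

\begin{lemma}\label{L_Keel}
The class $\psi$ is big on every irreducible subvariety of $\overline{M}_{\OQ}$ that
meets $M$.
\end{lemma}

\begin{proof}
See Keel \cite[Theorem 0.4]{Keel}.
\end{proof}

\subsection{Vojta's inequality}

\begin{proposition}\label{P_Vojta}
Let $V$ be a smooth projective variety over a number field $k$, $B$ a reduced normal
crossings divisor, $A$ an ample divisor, and $d,\ve>0$. There are a proper closed
subset $Z\supset B$ and a constant $C$, both effectively computable, such that
\[
h_{K_V+B}(z)\leq\sigma\big(L,S_B(z)\big)+\ve h_A(z)+C
\]
for every extension $L/k$ of degree at most $d$ and every $z\in V(L)\setminus Z$.
\end{proposition}

\begin{proof}
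For $L=k(z)$ this is \cite[Theorem A]{OAI}, conjectured in
\cite[Conjecture 2.3]{Vojta}. Indeed, the discriminant term and the truncated
counting function there add up to at most $\sigma(L,S_B(z))+O(1)$. For larger $L$ use
Lemma \ref{L_disc}.
\end{proof}

\section{Proof of Theorem \ref{T_geom}}

Put $\ell:=\dim V$ and $U:=V\setminus B$. Let $\widetilde U$ be the universal cover of
$U$, and $\Lambda$ its group of deck transformations. We write $(\cC_z,E_z,P_z)$ for
the fibre over $z\in V$, where $P_z$ is the last marked point.

Let $\cT\to U$ be the bundle of tangent directions to $\cC_z$ at $P_z$, that is, the
circle bundle of $\psi^{-1}$. We recall its flat structure, which goes back to
Nielsen; see \cite{Morita}. Let $\DD_z$ be the universal cover of
$\cC_z\setminus E_z$ based at $P_z$, with its hyperbolic metric. The geodesic rays from
the base point identify $\cT_z$ with the ideal boundary of $\DD_z$. A local
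differentiable trivialization of the pointed family consists of quasiconformal
maps, so its lift extends continuously to the ideal boundaries. The extension
matches the fixed points of corresponding deck transformations. As these are
dense, it is independent of the trivialization. Hence
\[
\cT=(\widetilde U\times\Sigma)/\Lambda
\]
as a topological bundle, where $\Sigma$ is an oriented circle on which $\Lambda$ acts by
orientation preserving homeomorphisms. We call a section \emph{flat} if it is locally
given by a constant point of $\Sigma$.

Let $\Gamma\to V$ be a morphism from a smooth projective curve whose image meets $U$.
Let $\Gamma^\circ$ be the preimage of $U$. We call the other points of $\Gamma$ punctures.

\begin{lemma}\label{L_flat}
The pull-back of $\cT$ to $\Gamma^\circ$ has flat sections over small punctured discs
around the punctures, such that its Euler number relative to these sections is
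$-\psi\cdot\Gamma$.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate centred at a puncture. Remove from $\cC_0$ the nodes and the
points of $E_0$, and let $Y$ be the connected component that contains $P_0$. By
stability, $Y$ has Euler characteristic at most $0$. Choose a smooth loop $c_0$ in $Y$,
based at $P_0$, which is not null-homotopic, has non-zero initial velocity, and meets
$P_0$ only at its ends. The pointed family is differentiably trivial near $c_0$. So we
obtain loops $c_t$ in $\cC_t\setminus E_t$ for all small $t$, which meet $P_t$ only at
their ends. Their initial velocities form a continuous section of $\psi^{-1}$ without
zeros on the whole disc. It suffices to show that, on the punctured disc, the
corresponding section of $\cT$ is homotopic to a flat one.

Let $t\neq0$. The surface $Y$, with its ends truncated, is embedded in
$\cC_t\setminus E_t$, and by stability no component of its complement is a disc. So its
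fundamental group injects, and $c_t$ has infinite order in $\pi_1(\cC_t\setminus E_t)$.
Lift the infinite iterate of $c_t$ to a path $\tilde c_t:[0,\infty)\to\DD_t$ that starts
at the base point. This path never returns to the base point. It tends, locally
uniformly in $t$, to the attracting or parabolic fixed point $\tilde c_t(\infty)$ of the
deck transformation defined by $c_t$. For $0<v\leq\infty$, take the direction of the
geodesic from the base point to $\tilde c_t(v)$. This section of $\cT$ is flat for
$v=\infty$, and tends to the direction of the initial velocity as $v\to0$.
\end{proof}

Let $s$ be a non-zero holomorphic $\ell$-form on $\widetilde U$, and let $\kappa>0$. In
local coordinates on $U$, and on one sheet of $\widetilde U$, write
\[
(\gamma^{-1})^*s=f_\gamma\,dz_1\wedge\dots\wedge dz_\ell\quad(\gamma\in\Lambda),
\qquad \Phi:=\sum_{\gamma\in\Lambda}|f_\gamma|^\kappa .
\]
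The function $\Phi$ does not depend on the sheet. We call $(s,\kappa)$
\emph{admissible} if
\begin{itemize}
\item[(a)] $\kappa=2$, or $s$ has no zeros; and
\item[(b)] $|z_1\cdots z_j|^\kappa\Phi$ is bounded near every point of $V$, in coordinates
in which $B$ has the equation $z_1\cdots z_j=0$ (with $j=0$ at points of $U$).
\end{itemize}

\begin{lemma}\label{L_key}
If $(s,\kappa)$ is admissible, then $\kappa(K_V+B)-\psi$ is pseudo-effective.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the normalization of a curve through a point of $U$ at which $\Phi\neq0$.
By Lemma \ref{L_BDPP} it suffices to prove that
$\psi\cdot\Gamma\leq\kappa(K_V+B)\cdot\Gamma$.

We work locally on $\Gamma^\circ$, with a coordinate $t=t_1+it_2$ and a lift to
$\widetilde U$. By (a) and (b), the functions $u_\gamma:=f_\gamma^{\kappa/2}$, with any
choice of branches, define a holomorphic map $u$ to the Hilbert space
$\ell^2(\Lambda)$. Its zeros are isolated. Put
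\[
p_\gamma:=\frac{|u_\gamma|^2}{\|u\|^2},\qquad
I:=\partial_t\partial_{\bar t}\log\|u\|^2=\frac{\|u^\perp\|^2}{\|u\|^2},
\]
where $u^\perp$ is the component of $\partial_tu$ orthogonal to $u$. At a zero of $u$ we
first divide $u$ by a power of the local coordinate. Then $(p_\gamma)$ is a smooth map
to $\ell^1(\Lambda)$ with $\sum p_\gamma=1$. We have
$\partial_tp_\gamma=\overline{u_\gamma}\,u^\perp_\gamma/\|u\|^2$, so the Cauchy--Schwarz
inequality gives
\begin{equation}\label{CS}
\sum_\gamma|\nabla p_\gamma|=2\sum_\gamma|\partial_tp_\gamma|\leq2\sqrt I ,
\end{equation}
where $\nabla$ is the gradient with respect to $(t_1,t_2)$.

The functions $\frac2\kappa\log(|z_1\cdots z_j|^\kappa\Phi)$ are the local weights of a
singular hermitian metric on $K_V+B$. Their pull-backs are subharmonic on
$\Gamma^\circ$. By (b) they are bounded above near the punctures, so they are subharmonic
on $\Gamma$. The curvature is therefore a positive measure of total mass
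$(K_V+B)\cdot\Gamma$, whence
\begin{equation}\label{area}
\frac2\pi\int_{\Gamma^\circ}I\,dt_1dt_2\leq\kappa\,(K_V+B)\cdot\Gamma .
\end{equation}

Next we construct a connection on $\cT$. Fix a probability measure $\mu$ on $\Sigma$ with
full support and without atoms, and put
\[
\nu_t:=\sum_\gamma p_\gamma(t)\,\gamma_*\mu .
\]
If the lift to $\widetilde U$ is moved by $\delta\in\Lambda$, then $\nu_t$ is replaced by
$\delta_*\nu_t$. So $\nu_t$ is a well-defined probability measure on the fibre $\cT_t$,
again with full support and without atoms. For $\theta,\xi\in\Sigma$, let $[\theta,\xi]$ be
the positively oriented arc from $\theta$ to $\xi$. Given $\theta$, put
\[
m_\gamma(\xi):=\gamma_*\mu([\theta,\xi]),\qquad
\tau_\theta(t,\xi):=\nu_t([\theta,\xi])=\sum_\gamma p_\gamma(t)\,m_\gamma(\xi).
\]
Then $\tau_\theta(t,\cdot)$ is a homeomorphism from the fibre to $\R/\Z$, and
$\tau_{\theta'}\equiv\tau_\theta-\tau_\theta(t,\theta')\pmod 1$, where the last term is smooth
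in $t$. These coordinates make $\cT$ a smooth principal $\R/\Z$-bundle over
$\Gamma^\circ$. Define the local $1$-form
\[
\alpha_\theta:=\int_\Sigma d_t\tau_\theta(t,\xi)\,\nu_t(d\xi)
=\sum_{\gamma,\delta}c_{\gamma\delta}\,p_\delta\,dp_\gamma,
\qquad c_{\gamma\delta}:=\int m_\gamma\,dm_\delta\in[0,1].
\]
It is smooth, and $\alpha_{\theta'}=\alpha_\theta-d_t\tau_\theta(t,\theta')$. Hence the forms
$d\tau_\theta-\alpha_\theta$ glue to a connection. By \eqref{CS},
\begin{equation}\label{conn}
|\alpha_\theta|\leq2\sqrt I\,|dt| .
\end{equation}

To estimate the curvature at a given $t$, put
$w_k(\xi):=\sum_\gamma(\partial p_\gamma/\partial t_k)\,m_\gamma(\xi)$ for $k=1,2$. Then
\[
d\alpha_\theta=\sum_{\gamma,\delta}c_{\gamma\delta}\,dp_\delta\wedge dp_\gamma
=\Big(\int_\Sigma (w_2\,dw_1-w_1\,dw_2)\Big)\,dt_1\wedge dt_2 .
\]
As $\xi$ runs once around $\Sigma$, the point $(w_1,w_2)$ describes a continuous plane
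curve. This curve is closed because $\sum p_\gamma=1$, and by \eqref{CS} its length is at
most $2\sqrt I$. The integral above is twice its signed area, up to sign. The
isoperimetric inequality, which holds for all closed rectifiable curves, gives
\begin{equation}\label{curv}
|d\alpha_\theta|\leq\frac{(2\sqrt I)^2}{2\pi}\,dt_1dt_2=\frac2\pi\,I\,dt_1dt_2 .
\end{equation}

Finally, remove from $\Gamma$ a small disc $|t|<\rho$ around each puncture, and along its
boundary take for $\theta$ the flat section of Lemma \ref{L_flat}. The Gauss--Bonnet
formula, \eqref{conn} and \eqref{curv} yield
\[
|\psi\cdot\Gamma|\leq\frac2\pi\int_{\Gamma^\circ}I\,dt_1dt_2
+\sum_{\text{punctures}}\ \int_{|t|=\rho}2\sqrt I\,|dt| .
\]
Let $J(\rho)$ be one of the boundary integrals. By the Cauchy--Schwarz inequality and
\eqref{area}, $\int_0J(\rho)^2\,d\rho/\rho$ converges, so $\liminf_{\rho\to0}J(\rho)=0$. We may
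thus choose the radii so that the boundary terms are arbitrarily small. The lemma
now follows from \eqref{area}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T_geom}]
The family gives a holomorphic map from $\widetilde U$ to the Teichm\"uller space of
$(r+1)$-pointed curves of genus $g$, which by Bers is a bounded domain. So there is a
bounded holomorphic map $\beta:\widetilde U\to\mathbb{C}^{3g-2+r}$ which is an embedding
near some point $z_0$. The function
\[
\varphi:=|\beta|^2+\ell\log|\beta-\beta(z_0)|^2
\]
is plurisubharmonic and bounded above. Let $s_0$ be a smooth $(\ell,0)$-form, supported
in a small neighbourhood of $z_0$, which is holomorphic and non-zero near $z_0$. On the
support of $\bar\partial s_0$, the function $\varphi$ is smooth and strictly
plurisubharmonic. Since $U$ carries a complete K\"ahler metric, so does
$\widetilde U$. By \cite[Th\'eor\`emes 4.1 and 5.1]{Demailly} there is an $(\ell,0)$-form
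$s_1$ with
\[
\bar\partial s_1=\bar\partial s_0,\qquad
\int_{\widetilde U}|s_1\wedge\overline{s_1}|\,e^{-\varphi}<\infty .
\]
As $e^{-\varphi}$ is not integrable at $z_0$, we have $s_1(z_0)=0$. Hence $s:=s_0-s_1$ is a
non-zero, square integrable holomorphic $\ell$-form.

We check (b) for $\kappa=2$. In coordinates as in (b), a point $z\in U$ near the origin is
the centre of a polydisc in $U$ whose first $j$ radii are $|z_1|/2,\dots,|z_j|/2$ and whose
other radii are fixed. Its preimage in $\widetilde U$ is a disjoint union of copies of
it, indexed by $\Lambda$. The mean value inequality on each copy gives
\[
\Phi(z)\ll|z_1\cdots z_j|^{-2}\int_{\widetilde U}|s\wedge\bar s| .
\]
So $(s,2)$ is admissible, and Lemma \ref{L_key} gives the first assertion.

Now let $\ell=1$. Since $\beta$ is bounded and non-constant, $\widetilde U$ is the unit
disc, with coordinate $w$ say. Take $s=dw$ and any $\kappa>1$. We have
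\[
|\gamma^*s|=(1-|\gamma w|^2)\,\frac{|dw|}{1-|w|^2},\qquad
1-|\gamma w|^2\leq4e^{-\operatorname{dist}(\gamma^{-1}0,\,w)},
\]
where the distance is that of curvature $-1$. The orbit of $0$ is uniformly
separated, so every ball of radius $R$ contains $O(e^R)$ of its points. Hence
$\sum_\gamma(1-|\gamma w|^2)^\kappa$ is bounded uniformly in $w$. The hyperbolic metric of
$U$ is $O(|dz|/|z|)$ at a point of $B$, so $(s,\kappa)$ is admissible. We apply Lemma
\ref{L_key} and let $\kappa\to1$.
\end{proof}

\section{Proof of Theorem \ref{T_main}}

Add to $S$ the prime ideals above $3$. Let $L$ be the field generated over $K$ by the
points of $E$ and the $3$-torsion of the Jacobian of $\cC$, and let $T$ be the set of its
prime ideals above $S$. The extension $L/K$ has degree bounded in terms of $g,r$, and is
unramified outside $S$. So by Lemma \ref{L_disc} these changes increase $\sigma$ by at
most $O(1)$. In the notation of Section \ref{S_moduli}, the pointed curve gives a point
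$z\in M(L)$ which is an integral point of $M$ outside $T$. We have to show that
\begin{equation}\label{goal}
h_\psi(z)\leq(c+\ve)\,\sigma(L,T)+O(1),
\end{equation}
with $c=2$ in general and $c=1$ under the additional hypothesis.

Let $Y\subset\overline{M}_{\OQ}$ be an irreducible closed subvariety that meets $M$. If
$c=1$, assume that the image of $Y\cap M$ in $M'$ has dimension at most $1$. By Noetherian
induction it suffices to prove \eqref{goal} for the points $z$ in a dense open subset of
each such $Y$, with a constant depending on $Y$. This is trivial if $\dim Y=0$.

Let $\dim Y>0$. We claim that there is a resolution $V\to Y$ such that the reduced
preimage $B$ of $Y\setminus M$ is a normal crossings divisor and
\begin{equation}\label{psef}
c(K_V+B)-\psi\quad\text{is pseudo-effective.}
\end{equation}
If $c=2$ or $\dim Y=1$, this follows from Hironaka's theorem and Theorem \ref{T_geom}. In
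the remaining case, $Y\cap M$ is the full preimage in $M$ of a curve in $M'$. Let $W$ be the
smooth projective model of that curve, and $B_W$ the set of its points which do not map
to $M'$. The universal cover of $W\setminus B_W$ has a non-constant map to a Teichm\"uller
space, so $\deg(K_W+B_W)>0$. Take for $V$ the minimal resolution of the stable curve over
$W$. Then $B$ is the sum of $E$ and the fibres over $B_W$, which are reduced. By \eqref{psi},
$K_V+B-\psi$ is the pull-back of $K_W+B_W$. This proves the claim.

By Lemma \ref{L_Keel} and \eqref{psef}, $K_V+B$ is big, and hence so is
$(c+\ve)(K_V+B)-\psi$. Let $A$ be ample on $V$. By (H1) there is $\eta>0$ such that,
outside a proper closed subset,
\begin{equation}\label{bigstep}
h_\psi\leq(c+\ve)\,h_{K_V+B}-\eta h_A+O(1).
\end{equation}

Let $k$ be a number field over which these data are defined. For a suitable integer
$N\geq1$, the morphism $V\to\overline{M}$ extends to the model of $V$ over $O_k[1/N]$, and
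maps the closure of $B$ into $\overline{M}\setminus M$. Add to $T$ the prime ideals
dividing $ND_k$, and then replace $L$ by $Lk$. By Lemma \ref{L_disc}, this changes
$\sigma(L,T)$ by $O(1)$. If $z$ lies in the open set over which $V\to Y$ is an isomorphism,
we may regard it as a point of $V(L)$, and then $S_B(z)\subset T$. Now \eqref{goal} follows,
outside a proper closed subset, from \eqref{bigstep} and Proposition \ref{P_Vojta},
applied with $\eta/(c+\ve)$ in place of $\ve$. \qed

\section{Proof of Theorem \ref{T_plane}}

Since $g\geq 2$, we have $m,n\geq2$. If $(x,y)$ is a singular point of $F=0$, then $x$ is a
zero of the resultant of $F$ and $\partial F/\partial Y$ with respect to $Y$, and so
$h(x)\leq(2m-1)h(F)+O(1)$. From now on we consider only non-singular points. As $y$ is a
zero of the non-zero polynomial $F(x,Y)$, we have
\begin{equation}\label{hy}
h(y)\leq h(F)+n\,h(x)+O(1).
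\end{equation}

We regard $(F,x,y)$ as a point of $\PP^{mn+m+n}\times\PP^1\times\PP^1$. By Noetherian
induction, it suffices to prove the bound on a dense open subset of each irreducible
closed subvariety, of positive dimension, in which the triples under consideration are
dense. Let $V$ be a resolution of such a subvariety. Over a dense open set $U\subset V$, the
curves $F=0$ are irreducible of bidegree $(n,m)$, their normalizations form a smooth
family of some genus $g\geq2$, and $(x,y)$ gives a section $P$ of this family. After blowing
up, we may assume that the moduli map extends to a morphism $V\to\overline{M}_{g,1}$.

Let $H_F,H_x,H_y$ be the pull-backs to $V$ of the hyperplane classes of the three
factors. Let $B$ be the sum of those prime divisors of $V$ at which the generic curve of
the family has bad reduction.

\begin{lemma}\label{L_bad}
The class $12gH_F-B$ is pseudo-effective.
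\end{lemma}

\begin{proof}
Choose a smooth projective variety $\cX$ and a morphism $\phi:\cX\to V$ with the given
generic fibre, which is the minimal regular model over every point of codimension $1$.
Put $\lambda_j:=c_1(\phi_*\omega_{\cX/V}^{j})$ for $j\geq1$. For a component $B_i$ of $B$, let
$e_i$ be the Euler characteristic of the fibre over a general point of $B_i$, minus that
of a smooth fibre. Then $e_i\geq1$ by \cite[III.11]{BHPV}. Put $B':=\sum e_iB_i$.

Over a general complete intersection curve $\Gamma$ of very ample divisors, $\cX$ restricts
to a smooth, relatively minimal fibred surface. If $\omega$ is its relative canonical
class, the formulas of Riemann--Roch and Noether read
\[
\lambda_j\cdot\Gamma=\lambda_1\cdot\Gamma+\binom j2\omega^2,\qquad
12\lambda_1\cdot\Gamma=\omega^2+B'\cdot\Gamma .
\]
Such curves span the space of numerical classes of $1$-cycles, so $\lambda_j$ is
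numerically equivalent to $\lambda_1+\binom j2(12\lambda_1-B')$. By Viehweg's weak
positivity theorem \cite[Theorem III]{Viehweg}, every $\lambda_j$ is pseudo-effective.
Letting $j\to\infty$, we see that $12\lambda_1-B'$ is pseudo-effective, and hence so is
$12\lambda_1-B$.

It remains to show that $gH_F-\lambda_1$ is effective. The equation $F=0$ defines an
integral hypersurface $\cY\subset\PP^1\times\PP^1\times V$, birational to $\cX$, with
$\omega_{\cY/V}=\mathcal{O}(n-2,m-2)\otimes\mathcal{O}(H_F)$. The direct image of this sheaf
on $V$ is a direct sum of copies of $\mathcal{O}(H_F)$. The trace map from a common
resolution of $\cX$ and $\cY$ embeds the sheaf $\phi_*\omega_{\cX/V}$, of rank $g$, in this
direct sum. Now take the $g$-th exterior power.
\end{proof}

\begin{lemma}\label{L_hodge}
The class $\frac43\psi+(6g+2)H_F-\frac{2(g-1)}mH_x$ is pseudo-effective.
\end{lemma}

\begin{proof}
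We use Lemma \ref{L_BDPP}. Let $\Gamma\to V$ be a smooth projective curve whose image meets
$U$, and put
\[
a:=\psi\cdot\Gamma,\qquad e:=H_F\cdot\Gamma,\qquad \xi:=H_x\cdot\Gamma .
\]
After passing to a finite cover of $\Gamma$, we may assume that the family has a semistable
minimal regular model $\cS_0\to\Gamma$. Blow up $\cS_0$ to a smooth surface $\cS$ on which the
coordinate $X$ is a morphism to $\PP^1$, and let $H$ be a general fibre of this morphism.
Let $\omega$ and $\Pi$ be the pull-backs to $\cS$ of $K_{\cS_0/\Gamma}$ and of the section $P$. The
degrees of $H,\omega,\Pi$ on a fibre over $\Gamma$ are $m$, $2g-2$, $1$. The classes $H$ and $\omega$
are nef, and
\[
H^2=0,\qquad \omega^2\geq0,\qquad \omega\cdot\Pi=-\Pi^2=a\geq0,\qquad H\cdot\Pi\geq\xi .
\]
The curve $H$ is the normalization of the cover of $\Gamma$ given by $F(c,Y)=0$, for a
general constant $c$. By adjunction, $H\cdot K_{\cS/\Gamma}$ is the degree of the ramification
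divisor of $H\to\Gamma$. This is at most the degree of the discriminant of $F(c,Y)$. So
\[
H\cdot\omega\leq H\cdot K_{\cS/\Gamma}\leq(2m-2)e .
\]

By the Hodge index theorem, $\|G\|:=(-G^2)^{1/2}$ is a seminorm on the classes of degree
$0$ on the fibres. The relations above give
\[
\Big\|\frac Hm-\Pi\Big\|^2\geq\frac{2\xi}m+a,\qquad
\Big\|\frac\omega{2g-2}-\Pi\Big\|^2\leq\frac{ga}{g-1},\qquad
\Big\|\frac Hm-\frac\omega{2g-2}\Big\|^2\leq\frac{2e}{g-1}.
\]
By squaring the triangle inequality we obtain
\[
\frac{2(g-1)}m\,\xi\leq a+2e+2\sqrt{2gae}\leq\frac43a+(6g+2)e .\qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T_plane}]
By the purity theorem of Moret-Bailly \cite{MB}, the smooth family of curves over $U$
extends to a smooth family over $V\setminus B$. Let $k$ be a number field over which
everything is defined, and replace $K$ by $Kk$. This changes $\delta_K$ by $O(1)$. The family
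spreads out over $O_k[1/N]$ for some $N\geq1$. So the curve attached to a point
$z=(F,x,y)\in U(K)$ has good reduction outside the set $S$ which consists of $S_B(z)$ and
the prime ideals dividing $N$.

Let $A$ be ample on $V$, and let $\ve>0$ be small. Outside a proper closed subset of $V$, we
get from (H1), (H3), Lemmas \ref{L_bad} and \ref{L_hodge}, and Theorem \ref{T_main} with
$r=0$,
\begin{align*}
\sigma(K,S)&\leq\delta_K+12g\,h(F)+\ve h_A(z)+O(1),\\
h_\psi(z)&\leq(2+\ve)\,\sigma(K,S)+O(1),\\
\frac{2(g-1)}m\,h(x)&\leq\frac43h_\psi(z)+(6g+2)\,h(F)+\ve h_A(z)+O(1).
\end{align*}
As $H_F+H_x+H_y$ is big, (H1) and \eqref{hy} also give $h_A(z)\ll h(F)+h(x)+1$ outside a
proper closed subset. Together these imply
\[
h(x)\leq\frac m{g-1}\Big((19g+1)\,h(F)+\frac43\delta_K\Big)
+c'\ve\big(h(F)+h(x)+\delta_K\big)+O(1),
\]
with $c'$ independent of $\ve$. Since $(19g+1)/(g-1)\leq39$, a sufficiently small $\ve$
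gives the bound of the theorem.

For the last assertion, consider
\[
F_a:=X-Y^m+(Y-a)\,G(X,Y),
\]
where $G\in\Z[X,Y]$ has bidegree $(n,m-1)$. As $G$ varies, the curves $F_0=0$ in
$\PP^1\times\PP^1$ have only the base points $(0,0)$ and $(\infty,0)$, and the general curve
is smooth there. By Bertini's theorem we can fix $G$ such that $F_0=0$ is smooth. Then
for all large integers $a$, the curve $F_a=0$ is smooth of genus $(m-1)(n-1)$. It contains
the point $(a^m,a)$, while $h(F_a)\leq\log a+O(1)$.
\end{proof}

\section{Proofs of Theorems \ref{T_super} and \ref{T_cubic}}

\begin{proof}[Proof of Theorem \ref{T_super}]
For $m\leq17$, inequality \eqref{super-x} follows from Theorem \ref{T_plane} with
$F=bY^m-f(X)$. Let $m\geq18$. The constants below depend only on $n$ and $d$. The zeros
$\alpha_1,\dots,\alpha_n$ of $f$ satisfy $\sum h(\alpha_i)\leq\hh+O(1)$, by
\cite[Theorem 1.6.13]{BG}. In particular we may assume that $y\neq0$. Clearly,
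\begin{equation}\label{my}
m\,h(y)\leq n\,h(x)+\hh+O(1).
\end{equation}

We apply Theorem \ref{T_main} to the pointed curve
$(\PP^1,\{\alpha_1,\dots,\alpha_n,\infty\},x)$, of type $(0,n+1)$. Let $S$ consist of the prime
ideals $\fp$ at which $y$ is not a unit, and of those with
\[
|a_0bD(f)|_\fp<\max(|b|_\fp,|a_0|_\fp,\dots,|a_n|_\fp)^{2n}.
\]
Since $a_0bD(f)$ is a form of degree $2n$ in $b,a_0,\dots,a_n$ with integer coefficients,
the product formula gives
\begin{equation}\label{sigmasuper}
\sigma(K,S)\leq\delta_K+2n\hh+2h(y)+O(1).
\end{equation}
At a prime ideal outside $S$ we can scale the equation so that its coefficients are
integral and $a_0$, $b$, $D(f)$ are units. Then $f(x)$ is a unit, so $x$ and the $\alpha_i$ are
integral and pairwise incongruent. Hence the pointed curve has good reduction outside $S$.

On a stable pointed curve of genus $0$, a section of $\omega(E)$ is determined by its
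residues, and these can be any numbers with sum $0$. So the forms $dX/(X-\alpha_i)$ come from
global sections of $\omega(E)$ on the universal curve. By \eqref{psi} and (H2),
\[
h\Big(\frac1{x-\alpha_1}:\dots:\frac1{x-\alpha_n}\Big)\leq h_\psi+O(1).
\]
For $0\leq j\leq n-1$ we have
\[
\frac{x^j}{\prod_l(x-\alpha_l)}
=\sum_{i=1}^n\frac{\alpha_i^j}{\prod_{l\neq i}(\alpha_i-\alpha_l)}\cdot\frac1{x-\alpha_i}.
\]
After multiplication by $\prod_{i<l}(\alpha_i-\alpha_l)$, the coefficients on the right become
polynomials of degree at most $n-1$ in each zero. Therefore
\[
(n-1)\,h(x)=h(1:x:\dots:x^{n-1})\leq h_\psi+(n-1)\hh+O(1).
\]
Together with \eqref{sigmasuper} and Theorem \ref{T_main} for $\ve=\frac14$, this gives
\[
(n-1)\,h(x)\leq\big(\tfrac{11}2n-1\big)\hh+\tfrac92h(y)+\tfrac94\delta_K+O(1).
\]
By \eqref{my} and $m\geq18$, we have $\frac92h(y)\leq\frac n4h(x)+\frac14\hh+O(1)$. Since
$n-1-\frac n4\geq\frac n4$, it follows that
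\[
n\,h(x)\leq22n\,\hh+9\,\delta_K+O(1).
\]
This implies \eqref{super-x}, and with \eqref{my} it implies \eqref{super-m}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_cubic}]
We may assume that $x\neq0$. Put $\Delta:=4a^3+27b^2$, and let $R$ be the product of the primes
$p\geq5$ dividing $\Delta$. The curve \eqref{cubic}, its point at infinity and the solution
form a pointed curve of type $(1,1)$ over $\Q$, with good reduction at the primes not
dividing $6R$. Since $\dim M_{1,1}=1$, Theorem \ref{T_main} gives
\[
h_\psi\leq(1+\tfrac12\ve)\log R+O(1).
\]

Let $\lambda$ be the Hodge bundle on $\Mbar_{1,1}$. On the universal curve, $\omega$ is the
pull-back of $\lambda$, so $\psi=\lambda(E)$ by \eqref{psi}. In its Weierstrass equation, $x$, $a$
and $\Delta$ are sections of $\lambda^2(2E)$, $\lambda^4$ and $\lambda^{12}$. Hence $x^6$, $a^3$, $\Delta$
are global sections of $\psi^{12}$. With $G:=\gcd(x^6,a^3,\Delta)$, we infer from (H2) that
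\[
6\log|x|-\log G\leq h(x^6:a^3:\Delta)\leq12h_\psi+O(1).
\]
A prime $p\geq5$ which divides $G$ divides both $a$ and $b$, so $p^2$ divides $\Delta$. As $G$
divides $\Delta$, it follows that $R^{12}G$ divides $\Delta^{12}$. Thus
\[
6\log|x|\leq(1+\tfrac12\ve)\log(R^{12}G)+O(1)\leq6(2+\ve)\log|\Delta|+O(1),
\]
which is the asserted bound.

That the exponent cannot be lowered is shown by the example of Elkies \cite{Elkies},
which we recall. Put
\begin{align*}
u&:=324t^4-360t^3+216t^2-84t+15,\\
v&:=36(54t^5-60t^4+45t^3-21t^2+6t-1).
\end{align*}
Then $u^3+33u-18(8t-1)=(9t^2-10t+3)v^2$. The equation $9t^2-10t+3=2z^2$ can be written as
$(9t-5)^2-18z^2=-2$. It has the solution $t=z=1$, and multiplication by even powers of
$17+4\sqrt{18}$ gives infinitely many others. Each of them gives a solution
$(x,y)=(2u,4zv)$ of \eqref{cubic} with $a=132$ and $b=-144(8t-1)$. Here $x$ has the order of
magnitude $t^4$, while $|\Delta|$ and $\max(|a|^3,|b|^2)$ have the order of magnitude $t^2$.
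\end{proof}

\end{document}
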